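\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\HD}{\operatorname{HD}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}

\title[Non-autonomous systems with overlaps]{Bowen's formula for non-autonomous\\ conformal iterated function systems\\ with overlaps}
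\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much separation is needed for Bowen's formula when a non-autonomous conformal iterated function system does not satisfy the open set condition. The maps are of class $C^{1+\gamma}$ and, within uniform bounds, depend arbitrarily on time.

Suppose that different compositions of $n$ consecutive maps stay $2^{-n\psi(n)}$ apart, and that the sum of their contraction ratios grows subexponentially. Let $T_j$ be a tower of $j$ twos. We prove that Bowen's formula holds if $\sum_j1/\psi(T_j)$ diverges, and we give a counterexample whenever the series converges. Thus separation $2^{-n\log^*n}$ suffices and $2^{-n(\log^*n)^{1+\eps}}$ does not. In particular, the recently proved exact overlaps conjecture does not extend to non-autonomous systems.

The positive result comes from a bound, valid at every point, on the number of overlapping pieces. Its proof is elementary. As an application, we extend the theorem of Shmerkin and Wu on Furstenberg's intersection conjecture to Moran sets with varying bases.
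\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Background}
A \emph{non-autonomous conformal iterated function system} on a compact set $X\subset\R^d$ is a sequence $\Phi=(\Phi^{(n)})_{n\ge1}$ of families $\Phi^{(n)}=(\phi^{(n)}_i)_{i\in I^{(n)}}$ of conformal contractions of $X$. A word $u$ in $I^{t+1,t+n}:=I^{(t+1)}\times\dots\times I^{(t+n)}$ determines a map, a piece and a size:
\[
 \phi_u:=\phi^{(t+1)}_{u_{t+1}}\circ\dots\circ\phi^{(t+n)}_{u_{t+n}},\qquad
 X_u:=\phi_u(X),\qquad r_u:=\sup_X|D\phi_u|.
\]
The pieces along an infinite word $\omega\in I^\infty:=\prod_{n\geq1} I^{(n)}$ shrink to a point $\pi(\omega)$, and these points form the \emph{limit set} $J(\Phi)$. The natural guess for its Hausdorff dimension is the \emph{Bowen dimension}
\[
 B(\Phi):=\inf\Big\{s\ge0:\liminf_{n\to\infty}\frac1n\log Z_{0,n}(s)<0\Big\},
 \qquad Z_{t,n}(s):=\sum_{u\in I^{t+1,t+n}}r_u^s .
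\]
The identity $\HD(J(\Phi))=B(\Phi)$ is \emph{Bowen's formula}. For autonomous systems, where $\Phi^{(n)}$ does not depend on $n$, it goes back to Moran \cite{moran} and Bowen \cite{bowen}. Rempe-Gillen and Urba\'nski \cite{RU} proved it for non-autonomous systems whose alphabets grow subexponentially, and showed that this growth condition is optimal. Their theory assumes the \emph{open set condition}: pieces of the same level have disjoint interiors.

\subsection*{Overlapping systems}
For autonomous systems, much is now known without this condition. Hochman \cite{hochman} proved that a self-similar subset of the line has dimension $\min(1,B(\Phi))$ if different compositions of length $n$ are at least $c^n$ apart. Very recently, OpenAI \cite{openai} and Kittle and Kogler \cite{KK} settled the \emph{exact overlaps conjecture}, by showing that the compositions need only be different. These proofs rely on the fact that the same maps act at every scale.

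We ask what replaces the open set condition when the maps change arbitrarily with time. We work with \emph{regular} systems: the alphabets have bounded size, the derivatives are bounded away from $0$ and $1$, and the maps are uniformly $C^{1+\gamma}$ (Definition~\ref{defn:regular}). No stationarity or recurrence is assumed.

Let $\psi:\N\to[1,\infty)$ be non-decreasing. We call $\Phi$ \emph{uniformly $\psi$-separated} if, for all large $n$ and all $t\geq0$,
\begin{equation}\label{eqn:uniformsep}
 |\phi_u(y)-\phi_v(y)|\ge2^{-n\psi(n)}\qquad(y\in X;\ u,v\in I^{t+1,t+n},\ u\ne v).
\end{equation}
Constant $\psi$ corresponds to exponential separation. Our positive results need only a weaker property, which we call \emph{$\psi$-separation}. It allows subexponentially many compositions to come together, and is required only on average over $t$ (Definition~\ref{defn:separated}). The open set condition implies it. So do several arithmetic conditions, and it holds almost surely after random perturbation; see Section~\ref{sec:examples}.

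We must also rule out overlaps that are forced by a lack of room. The \emph{uniform Bowen dimension} is
\[
 B^*(\Phi):=\inf\Big\{s\ge0:\sup_{t,n}Z_{t,n}(s)<\infty\Big\}.
\]
It equals $B(\Phi)$ for autonomous systems. The inequality $B^*(\Phi)\le1$ says that $\sup_tZ_{t,n}(1)$ grows subexponentially in $n$; on the line, it follows from the open set condition. An alternative hypothesis, which makes sense for limit sets of larger dimension, is that $\Phi$ is \emph{thin}. Roughly, this means that the pieces of the limit set have box dimension uniformly less than one along every line (Definition~\ref{defn:thin}).

\subsection*{Bowen's formula}
Define $T_0:=1$ and $T_{j+1}:=2^{T_j}$, and let $\log^*n$ be the least $j\ge1$ with $T_j\ge n$.

\begin{thm}[Bowen's formula for separated systems]\label{thm:main}
Suppose that
\begin{equation}\label{eqn:divergence}
 \sum_{j=1}^\infty\frac1{\psi(T_j)}=\infty .
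\end{equation}
Let $\Phi$ be a regular, $\psi$-separated system in $\R^d$. If $B^*(\Phi)\le1$, or if $\Phi$ is thin, then $\HD(J(\Phi))=B(\Phi)$.

Conversely, suppose that the series converges, and let $\eps>0$. Then there is a uniformly $\psi$-separated system $\Phi$ on $[0,1]$, with two similarities of ratio $1/2$ at each level and without exact overlaps, such that $B(\Phi)=B^*(\Phi)=1$ and $\HD(J(\Phi))<\eps$.
\end{thm}

So exponential separation is enough, and so is $\psi=\log^*$, while $\psi=(\log^*)^{1+\eps}$ is not. Hochman's hypothesis, which has turned out to be unnecessary for self-similar sets on the line, is thus very nearly optimal once the maps may vary. The hypothesis on room cannot be dropped, even on the line and with $B(\Phi)<1$ (Proposition~\ref{prop:room}).

The first half of the theorem follows from a stronger statement, which controls the overlaps at every point. For $0<r<1$, let $\cW(r)$ be the set of words $\omega\in I^{1,n}$, $n\geq1$, such that $r_\omega\le r$ and no proper prefix of $\omega$ has this property. Put
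\[
 \cN(r):=\sup_{x\in\R^d}\#\{\omega\in\cW(r):X_\omega\cap B(x,r)\ne\emptyset\}.
\]
Under the open set condition, $\cN(r)$ is bounded.

\begin{thm}[Number of overlapping pieces]\label{thm:overlaps}
Let $\Phi$ be regular and $\psi$-separated, where $\psi$ satisfies \eqref{eqn:divergence}. Then
\[
 \limsup_{r\to0}\frac{\log\cN(r)}{\log(1/r)}\le\max(0,B^*(\Phi)-1).
\]
If $\Phi$ is thin, then the left-hand side is zero.
\end{thm}

Give $I^\infty$ the metric in which two different words have distance $r_u$, where $u$ is their longest common prefix.

\begin{cor}[The coding map preserves dimension]\label{cor:coding}
Under the hypotheses of the first half of Theorem~\ref{thm:main}, every set $E\subset I^\infty$ has the same Hausdorff, packing, upper box and lower box dimensions as $\pi(E)$.
\end{cor}

For autonomous systems on the line, no hypothesis on room is needed. We obtain a version of Hochman's theorem for maps that are merely $C^{1+\gamma}$.

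\begin{cor}[Autonomous systems]\label{cor:autonomous}
Let $\Phi$ be an autonomous regular system on an interval. If $\Phi$ is $\psi$-separated and \eqref{eqn:divergence} holds, then $\HD(J(\Phi))=\min(1,B(\Phi))$.
\end{cor}

To prove Theorem~\ref{thm:overlaps}, suppose that exponentially many pieces pile up at a point, and choose one of them at random. For each block of its symbols, consider the entropy that remains once the position of the block's own piece is known. This quantity is subadditive, so it is almost additive at some block length. A block of that length is almost independent of the point to which it is applied, and also of the fine position of the image. If two blocks send the same point to nearby but different places, we then obtain a translation that almost preserves the law of the point. Iterating the translation shows that this law is spread along a line over many scales. Since a single piece cannot be spread in this way, the remaining entropy per symbol must have dropped by about $1/\psi$. Each such drop costs three exponentiations of the block length, which accounts for the towers in \eqref{eqn:divergence}.

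The appendix contains an application to intersections. Let $(b_n)$ be a bounded sequence of integers $b_n\ge2$, and let $\emptyset\ne D_n\subset\{0,\dots,b_n-1\}$. The \emph{digit set}
\[
 A=\Big\{\sum_{n\geq1}\frac{d_n}{b_1\cdots b_n}:d_n\in D_n\Big\}
\]
is the limit set of the maps $x\mapsto(x+a)/b_n$, $a\in D_n$. We write $B^*(A)$ for the uniform Bowen dimension of this system. The \emph{height} of a positive rational number is the larger of its numerator and denominator in lowest terms. We call two sequences of bases \emph{independent} if, for some $c>0$, all quotients
\[
 \frac{b_{m+1}\cdots b_{m+k}}{b'_{m'+1}\cdots b'_{m'+k'}}
\]
have height at least $2^{c(k+k')}$. This holds when every $b_n$ is coprime to every $b'_m$. It also holds for constant, multiplicatively independent bases.

\begin{thm}[Intersections of digit sets]\label{thm:intersections}
Let $A$ and $A'$ be digit sets with independent sequences of bases. Then, for all real $\tau\ne0$ and $z$, the upper box dimension of $A\cap(\tau A'+z)$ is at most $\max(0,B^*(A)+B^*(A')-1)$.
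\end{thm}

For constant bases and digits, this is equivalent to Furstenberg's intersection conjecture \cite{furstenberg}, which was proved by Shmerkin \cite{shmerkin} and Wu \cite{wu}; see also \cite{austin}.

\subsection*{Previous and related results}
The closest precedent is the work of Shmerkin \cite{shmerkin}. His theorem on $L^q$ dimensions gives the bound of Theorem~\ref{thm:overlaps} for exponentially separated self-similar systems on the line. It also covers homogeneous systems of similarities driven by a suitable uniquely ergodic transformation. Jordan and Rapaport \cite{JR} used it to treat projections of ergodic measures. Saglietti, Shmerkin and Solomyak \cite{SSS} proved a version of Hochman's theorem for random self-similar measures. For non-autonomous conformal systems with overlaps, Nakajima \cite{nakajima} obtained the dimension for almost every parameter in a transversal family.

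Hochman's theorem has been extended to autonomous analytic systems by Rapaport \cite{rapaport} on the line, and by Feng and Rapaport \cite{FR} in the plane. They measure separation in the supremum norm, so their theorems are not contained in ours. The role of saturation along subspaces in higher dimensions, which thinness excludes, was identified by Hochman \cite{hochmanRd}. Regularity is more restrictive than the growth conditions of \cite{RU}; we do not treat unbounded alphabets.

The principle that a lack of entropy growth forces local saturation is due to Hochman \cite{hochman}. Proposition~\ref{prop:entropy} is a form of it for nonlinear maps and dependent random variables; a different entropy growth theorem without independence appears in \cite{wu2}. Adding up the effects of pairs of nearby points, one scale at a time, is also central to \cite{openai}; see the account in \cite{rapaport2}. The use of translated grids to avoid an error at each scale is taken from \cite{varju}, and our choice of block length resembles Tao's entropy decrement argument \cite{tao}. The proofs of our main theorems use none of these results, only basic facts about Shannon entropy.

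\subsection*{Structure of the paper}
Section~\ref{sec:definitions} fixes definitions and notation. In Section~\ref{sec:entropy} we prove an entropy inequality for a random map applied to a random point. Section~\ref{sec:clusters} uses it to bound balanced families of overlapping pieces. The positive results are deduced in Section~\ref{sec:approximation} by passing to subfamilies. Counterexamples are constructed in Section~\ref{sec:counterexamples}, and Section~\ref{sec:examples} lists some classes of separated systems. Theorem~\ref{thm:intersections} is proved in the appendix.

\section{Definitions and First Estimates}\label{sec:definitions}

Logarithms are to base $2$, and balls are closed. The letter $C$ denotes constants whose value may change from line to line. We fix a compact convex set $X\subset\R^d$ with non-empty interior, and a bounded convex open set $V\supset X$.

\begin{defn}[Regular systems]\label{defn:regular}
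The system $\Phi$ is \emph{regular} if there are constants $q$, $K_0$, $0<\gamma\le1$ and $0<\rho\le\eta<1$ with the following properties. For all $n$ we have $1\le\#I^{(n)}\le q$. Each $\phi=\phi_i^{(n)}$ is an injective conformal $C^1$ map of $V$ into $V$ with $\phi(X)\subset X$, and
\[
 \rho\le|D\phi(x)|\le\eta,\qquad |D\phi(x)-D\phi(y)|\le K_0|x-y|^\gamma\qquad(x,y\in V).
\]
\end{defn}

Words need not start at time $1$, and empty words have size $1$. We abbreviate $I^n:=I^{1,n}$.

\begin{lem}[Distortion]\label{lem:distortion}
For a regular system there is $K\ge1$ such that, for all consecutive words $u,v$ and all $x,y\in X$,
\begin{gather*}
 \rho^{|u|}\le r_u\le\eta^{|u|},\qquad K^{-1}r_ur_v\le r_{uv}\le r_ur_v,\\
 K^{-1}r_u|x-y|\le|\phi_u(x)-\phi_u(y)|\le r_u|x-y|,\\
 |D\phi_u(x)-D\phi_u(y)|\le Kr_u|x-y|^\gamma .
\end{gather*}
\end{lem}
\begin{proof}
The argument is standard; compare \cite{MU}. The images of $x,y\in V$ under the last $j$ maps of $u$ are at most $\eta^j|x-y|$ apart. Hence the oscillation of $\log|D\phi_u|$ on $V$ is bounded independently of $u$. This gives the first line. The third follows by changing the factors in the chain rule one at a time. The upper bound in the second line holds by convexity. For the lower bound, put $\delta:=\frac12\min(|x-y|,\dist(X,\partial V))$. Then $\phi_u(B(x,\delta))$ contains a ball of radius $r_u\delta/C$ about $\phi_u(x)$, and it does not contain $\phi_u(y)$ if $y\neq x$.
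\end{proof}

\begin{defn}[Separation]\label{defn:separated}
For $t\ge0$ and $n\ge1$, let
\begin{align*}
 m_t(n)&:=\sup_{x\in\R^d,\ y\in X}\#\{u\in I^{t+1,t+n}:|\phi_u(y)-x|\le2^{-n\psi(n)}\},\\
 \overline m(n)&:=\limsup_{N\to\infty}\frac1N\sum_{t=0}^{N-1}\log m_t(n).
\end{align*}
We say that $\Phi$ is \emph{$\psi$-separated} if $\overline m(n)/n\to0$ as $n\to\infty$.
\end{defn}

Condition \eqref{eqn:uniformsep} gives $m_t(n)\le3^d$, so uniformly $\psi$-separated systems are $\psi$-separated.

Let $A[r]$ denote the closed $r$-neighbourhood of a set $A\subset\R^d$. For closed $A$, let $\cL(A)$ be the supremum, over all lines $\Lambda$, of the one-dimensional measure of $A\cap\Lambda$. For $\lambda\geq1$, the set $A[\lambda r]$ is covered by $C\lambda^d$ translates of $A[r]$. Therefore
\begin{equation}\label{eqn:doubling}
 \cL(A[\lambda r])\le C\lambda^d\,\cL(A[r]).
\end{equation}

\begin{defn}[Thin systems]\label{defn:thin}
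Let $J^{(n)}$ be the limit set of the shifted system $(\Phi^{(n+j)})_{j\ge1}$. For a possibly empty word $u$ ending at time $n$, put $J_u:=\phi_u(J^{(n)})$. We say that $\Phi$ is \emph{thin} if there are $C,\kappa>0$ such that
\[
 \cL(J_u[\delta r_u])\le C\delta^\kappa r_u\qquad\text{for all words $u$ and all }0<\delta\le1.
\]
\end{defn}

For $d=1$, this says that the sets $J^{(n)}$ have upper box dimension less than one, uniformly in $n$.

\subsection*{Entropy}
All random variables whose entropy we consider take finitely many values. We write $\HH$ for Shannon entropy and $\II$ for mutual information; see \cite{CT}. For $x\in\R^d$ and an integer $\ell\geq0$, let $[x]_\ell$ be the half-open dyadic cube of side $2^{-\ell}$ containing $x$. We call $\ell$ its \emph{level}.

Two random variables are \emph{equivalent} if each determines the other up to a bounded number of possibilities. Replacing a variable by an equivalent one changes any conditional entropy in which it appears by a bounded amount.

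Recall that $\II(U;Y\mid W)$ is the expected relative entropy of the law of $Y$ given $(U,W)$ with respect to the law of $Y$ given $W$. We use two lower bounds for the relative entropy of $\mu'$ with respect to $\mu$. It is at least $\sup_A|\mu'(A)-\mu(A)|^2$, by Pinsker's inequality. It is also at least $-\log\mu(A)$ whenever $\mu'(A)=1$, by Jensen's inequality.

\section{An entropy inequality for random maps}\label{sec:entropy}

This section involves no dynamics. Let $U$ be a random variable, and let $y$ be a random point of $X$ with law $\mu$. They need not be independent. For each value $u$ of $U$, let $f_u:X\to\R^d$ be a $C^1$ map such that, for all $z,z'\in X$,
\begin{equation}\label{eqn:fu}
\begin{gathered}
 K^{-1}|z-z'|\le|f_u(z)-f_u(z')|\le K|z-z'|,\\
 |Df_u(z)-Df_u(z')|\le K|z-z'|^\gamma .
\end{gathered}
\end{equation}
Put $x:=f_U(y)$. Suppose that neither $y$ nor the fine position of $x$ says much about $U$. We shall show that $y$ then essentially determines the digits of $x$, except at scales where $\mu$ has the following property.

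\begin{defn}[Spread measures]\label{defn:spread}
Fix $C_*\ge1$, and let $\ell,w\ge0$ be integers. We say that $\mu$ is \emph{$(\ell,w)$-spread at $y$} if
\[
 \mu(A)\le C_*\,\frac{\cL(A[2^{-\ell}])}{r}\,\mu(B(y,3r))
\]
whenever $2^{-\ell}\le r\le2^{w-\ell}$ and $A\subset B(y,r)$.
\end{defn}

\begin{prop}[Entropy and spread scales]\label{prop:entropy}
There are $C_*$, $C$ and $w_0$, depending only on $d$, $K$ and $\gamma$, such that for all integers $w\ge w_0$ and $L\ge0$,
\[
 \HH([x]_L\mid[x]_0,y)\le d\sum_{w\le\ell<L}\PP\big(\mu\text{ is $(\ell,w)$-spread at }y\big)
 +C2^{-w/2}L+2^{Cw}(\mathcal I+1),
\]
where $\mathcal I:=\II(U;y)+\II(U;[x]_L\mid[x]_0)$.
\end{prop}

\begin{proof}
Throughout, $w$ is large and $\beta:=2^{-(6d+1)w}$. Let $S$ be the random matrix obtained by rounding the entries of $Df_U(y)$ to multiples of $2^{-4w}$. Then $\HH(S)\le Cw$ and $|S|,|S^{-1}|\le2K$.

Call $\ell$ \emph{admissible} if $5w/\gamma\le\ell\le L-3w$. Given such an $\ell$, we refer to cubes of level $\ell+3w$ as \emph{small}. Consider an outcome with $U=u$, and put $D:=[y]_{\ell-3w}$ and $D':=[x]_{\ell-3w}$. Let $\bar\mu$ be the law of $y$ conditioned on the cube $D$, and let $\bar\nu$ be the law of $x$ conditioned on $D'$. Let $\bar\mu_u$ and $\bar\nu_u$ be the same laws, conditioned also on $U=u$. The outcome is \emph{good at level $\ell$} if the following hold.
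\begin{enumerate}
\item[(i)] The distances from $y$ to $\partial D$ and from $x$ to $\partial D'$ are at least $2^{2w-\ell}$. The distance from $x$ to $\partial[x]_{\ell+1}$ is at least $2^{-w-\ell}$.
\item[(ii)] $\bar\mu([y]_{\ell+3w})\ge\beta$ and $\bar\nu([x]_{\ell+3w})\ge\beta$.
\item[(iii)] $|\bar\mu_u(A)-\bar\mu(A)|\le\beta^4$ and $|\bar\nu_u(A)-\bar\nu(A)|\le\beta^4$ for all unions $A$ of small cubes.
\end{enumerate}
Let $p_\ell$ be the probability that the outcome is not good at level $\ell$.

We are free to translate the dyadic grid. Doing so changes $\HH([x]_L\mid[x]_0,y)$ and $\mathcal I$ by bounded amounts, and has no effect on Definition~\ref{defn:spread}. For a uniformly random translation in $[0,1)^d$, condition (i) fails with probability at most $C2^{-w}$. So we may fix a translation for which the failure probabilities of (i), summed over admissible $\ell$, total at most $C2^{-w}L$.

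Each of $D$ and $D'$ contains $2^{6dw}$ small cubes. Hence (ii) fails with probability at most $2^{1-w}$. By the inequalities of Pinsker and Markov, (iii) fails with probability at most
\[
 \beta^{-8}\big(\II(U;[y]_{\ell+3w}\mid[y]_{\ell-3w})+\II(U;[x]_{\ell+3w}\mid[x]_{\ell-3w})\big).
\]
Applying the chain rule along each residue class of $\ell$ modulo $6w$, we obtain
\begin{equation}\label{eqn:bad}
 \sum_{\ell\text{ admissible}}p_\ell\le C2^{-w}L+6w\beta^{-8}(\mathcal I+C).
\end{equation}

\begin{claim}
Suppose that two outcomes are good at level $\ell$ and give the same values of $y$, $S$ and $[x]_\ell$, but different values of $[x]_{\ell+1}$. Then $\mu$ is $(\ell,w)$-spread at $y$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $u$ and $v$ be the two values of $U$. The two outcomes share $D$ and $D'$, and hence $\bar\mu$ and $\bar\nu$. Define
\[
 g_u(z):=f_u(y)+S(z-y),\qquad g_v(z):=f_v(y)+S(z-y).
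\]
Then $g_v^{-1}\circ g_u$ is translation by $\tau:=S^{-1}(f_u(y)-f_v(y))$. By the assumption and (i),
\begin{equation}\label{eqn:tau}
 C^{-1}2^{-w-\ell}\le|\tau|\le C2^{-\ell}.
\end{equation}
Put $\delta:=2^{-\ell-3w}$. For $z\in X$ with $|z-y|\le C2^{w-\ell}$, it follows from \eqref{eqn:fu} and $\gamma(\ell-w)\ge4w$ that
\begin{equation}\label{eqn:linear}
 |f_u(z)-g_u(z)|\le C\delta,\qquad|f_v(z)-g_v(z)|\le C\delta.
\end{equation}
The sets used below lie within distance $C2^{w-\ell}$ of $y$ or of $f_u(y)$, by \eqref{eqn:fu}. So (i) ensures that they lie in $D$ or $D'$, respectively.

Let $c_u:=\PP(y\in D\mid U=u)/\PP(x\in D'\mid U=u)$, and define $c_v$ likewise. Since $f_u$ is injective,
\[
 \bar\nu_u(f_u(A))=c_u\,\bar\mu_u(A)\qquad\text{if $A\subset D\cap X$ and $f_u(A)\subset D'$.}
\]
Apply this to $[y]_{\ell+3w}\cap X$ and to $f_u^{-1}([f_u(y)]_{\ell+3w})$. Then (ii) and (iii) give $\beta/2\le c_u\le2/\beta$. The same holds for $v$. By symmetry, we may assume that $c_v\le c_u$.

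Let $A\subset B(y,3\cdot2^{w-\ell})$. In the next display, a superscript $+$ denotes a $C\delta$-neighbourhood, with $C$ increasing from line to line. By (iii) and \eqref{eqn:linear},
\begin{align*}
 c_u\,\bar\mu(A)&\le c_u\,\bar\mu_u(A^+)+2\beta^3\\
 &\le\bar\nu_u(g_u(A)^+)+2\beta^3\\
 &\le\bar\nu_v(g_u(A)^+)+4\beta^3\\
 &\le c_v\,\bar\mu_v((A+\tau)^+)+4\beta^3\\
 &\le c_v\,\bar\mu((A+\tau)^+)+6\beta^3 .
\end{align*}
Dividing by $c_u$, we find that $\bar\mu$ is almost non-decreasing under translation by $\tau$:
\begin{equation}\label{eqn:invariance}
 \bar\mu(A)\le\bar\mu(A[C\delta]+\tau)+12\beta^2 .
\end{equation}

Now let $2^{-\ell}\le r\le2^{w-\ell}$ and $\emptyset\ne A\subset B(y,r)$. Put $h:=\lceil r/|\tau|\rceil$. By \eqref{eqn:tau} we have $h\le C2^{2w}$, so $Ch\delta\le2^{-\ell-1}$ and $12h\beta^2\le2^{-w}\beta$. Iterating \eqref{eqn:invariance} gives
\begin{equation}\label{eqn:iterated}
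 \bar\mu(A)\le\bar\mu(A[2^{-\ell-1}]+j\tau)+2^{-w}\beta\qquad(0\le j<h).
\end{equation}
All the sets on the right are contained in $B(y,3r)$.

If a point $z$ belongs to the $j$-th of these sets, then $A[2^{-\ell}]$ contains the segment that starts at $z-j\tau$, has direction $\tau$ and has length $\min(|\tau|,2^{-\ell-1})\ge|\tau|/C$. For different $j$, these segments lie on the same line and do not overlap. So $z$ belongs to at most $C\cL(A[2^{-\ell}])/|\tau|$ of the sets. Averaging \eqref{eqn:iterated} over $j$ yields
\[
 \bar\mu(A)\le C\,\frac{\cL(A[2^{-\ell}])}{r}\,\bar\mu(B(y,3r))+2^{-w}\beta .
\]
The last term can be absorbed into the first, because $\cL(A[2^{-\ell}])/r\ge2^{-w}$ and, by (ii), $\bar\mu(B(y,3r))\ge\beta$. As $\bar\mu$ is proportional to $\mu$ on $D$, the claim follows with a suitable $C_*$.
\end{proof}

By the claim, $[x]_{\ell+1}$ is a function of $([x]_\ell,y,S)$ on the set of good outcomes for which $\mu$ is not $(\ell,w)$-spread at $y$. In any case it takes at most $2^d$ values once $[x]_\ell$ is given. The indicator of an event of probability $p$ has entropy at most $2\sqrt p$. Hence, for admissible $\ell$,
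\[
 \HH([x]_{\ell+1}\mid[x]_\ell,y,S)\le d\,\PP\big(\mu\text{ is $(\ell,w)$-spread at }y\big)+(d+2)\sqrt{p_\ell}.
\]
There are at most $Cw$ other levels $0\le\ell<L$, and for each of them the left-hand side is at most $d$. Sum over $\ell$ and add $\HH(S)$. The proposition follows from \eqref{eqn:bad} and the inequality $\sqrt{p_\ell}\le2^{-w/2}+2^{w/2}p_\ell$.
\end{proof}

\section{Balanced clusters}\label{sec:clusters}

We now prove Theorem~\ref{thm:overlaps} for families of words that all contract at the same rate. This restriction is removed in the next section.

Let $\Phi$ be regular, and fix points $x_n\in J^{(n)}$. For $\omega\in I^N$ and $0\le a\le b\le N$, we write
\[
 \omega_{ab}:=\omega_{a+1}\dots\omega_b,\qquad z_{ab}=z_{ab}(\omega):=\phi_{\omega_{ab}}(x_b).
\]
Note that $z_{ac}=\phi_{\omega_{ab}}(z_{bc})$ for $a\le b\le c$.

\begin{defn}[Balanced clusters]\label{defn:cluster}
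A non-empty set $\cF\subset I^N$ is a \emph{balanced cluster} with constants $C_0,\kappa>0$ if there are integers $0=\ell_0<\ell_1<\dots<\ell_N$ with the following properties.
\begin{enumerate}
\item[(a)] $\lfloor\log(1/r_{\omega_{0k}})\rfloor=\ell_k$ for all $\omega\in\cF$ and $k\le N$.
\item[(b)] Some ball of radius $C_02^{-\ell_N}$ meets every $X_\omega$, $\omega\in\cF$.
\item[(c)] If $b\le k<k'\le c$ and $v$ is a word, then $Y:=\{z_{bc}(\omega):\omega\in\cF,\ \omega_{bk}=v\}$ satisfies
\[
 \cL\big(Y[2^{-(\ell_{k'}-\ell_b)}]\big)\le C_0\,2^{-\kappa(\ell_{k'}-\ell_k)}\,2^{-(\ell_k-\ell_b)}.
\]
\end{enumerate}
\end{defn}

\begin{prop}[Balanced clusters are small]\label{prop:clusters}
Let $\Phi$ be regular and $\psi$-separated, where $\psi$ satisfies \eqref{eqn:divergence}. Let $C_0,\kappa,\theta>0$. If $N$ is sufficiently large, then every balanced cluster $\cF\subset I^N$ with constants $C_0,\kappa$ has fewer than $2^{\theta N}$ elements.
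\end{prop}

For the next three lemmas, fix a balanced cluster $\cF$ and let $\omega$ be uniformly distributed on it. Constants may depend on $\Phi$, $C_0$ and $\kappa$, but not on $\cF$ or $N$. By (a) and Lemma~\ref{lem:distortion}, the size of $\omega_{ab}$ is comparable to $2^{-(\ell_b-\ell_a)}$. There is also an integer $C_1$ such that $1\le\ell_{k+1}-\ell_k\le C_1$ for all $k$.

The position of the block $\omega_{ab}$, and the entropy which that position leaves undetermined, are
\[
 P_{ab}:=[z_{ab}]_{\ell_b-\ell_a},\qquad F(a,b):=\HH(\omega_{ab}\mid P_{ab})+C_2 .
\]
The constant $C_2$ is chosen in the following lemma. For $c\ge b$, both $z_{ab}$ and $z_{ac}$ belong to $X_{\omega_{ab}}$. Hence $[z_{ac}]_{\ell_b-\ell_a}$ is equivalent to $P_{ab}$.

\begin{lem}[Subadditivity]\label{lem:subadditive}
If $C_2$ is large enough, then for all $a\le b\le c\le c'$,
\[
 0\le\II\big(\omega_{ab};[z_{ac'}]_{\ell_c-\ell_a}\bigm|[z_{ac'}]_{\ell_b-\ell_a}\big)\le F(a,b)+F(b,c)-F(a,c).
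\]
\end{lem}
\begin{proof}
Up to a bounded error, the mutual information equals $\HH(\omega_{ab}\mid P_{ab})-\HH(\omega_{ab}\mid P_{ac})$. By Lemma~\ref{lem:distortion}, the pair $(\omega_{ab},P_{ac})$ determines $P_{bc}$ up to boundedly many possibilities. Therefore
\begin{align*}
 \HH(\omega_{ac}\mid P_{ac})&=\HH(\omega_{ab}\mid P_{ac})+\HH(\omega_{bc}\mid\omega_{ab},P_{ac})\\
 &\le\HH(\omega_{ab}\mid P_{ac})+\HH(\omega_{bc}\mid P_{bc})+C.
\end{align*}
Combine the two statements, and choose $C_2$ larger than the total error.
\end{proof}

Condition (c) shows that each spread scale contributes a definite amount to the failure of additivity.

\begin{lem}[The cost of spread scales]\label{lem:cost}
Let $R,m\ge1$ be integers, and put $k_i:=b+iR$, $c:=k_m\leq N$, $L:=\ell_c-\ell_b$ and $w:=2C_1R+d$. Let $\mu$ be the law of $y:=z_{bc}$. Then
\[
 \sum_{w\le\ell<L}\PP\big(\mu\text{ is $(\ell,w)$-spread at }y\big)
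 \le C\Big(\sum_{i=0}^{m-1}F(k_i,k_{i+1})-F(b,c)\Big)+Cm,
\]
where $C$ may also depend on $C_*$, but not on $R$ or $m$.
\end{lem}
\begin{proof}
Put $L_i:=\ell_{k_i}-\ell_b$, so that $R\le L_{i+1}-L_i\le C_1R$. Let
\[
 G_i:=\II\big(\omega_{bk_i};[y]_{L_{i+1}}\bigm|[y]_{L_i}\big).
\]
By Lemma~\ref{lem:subadditive}, $0\le G_i\le F(b,k_i)+F(k_i,k_{i+1})-F(b,k_{i+1})$. Hence
\begin{equation}\label{eqn:telescope}
 \sum_{i=0}^{m-1}G_i\le\sum_{i=0}^{m-1}F(k_i,k_{i+1})-F(b,c)+C_2.
\end{equation}

Fix $i\le m-2$ and $\ell$ with $L_{i+1}\le\ell<L_{i+2}$. Let $D:=[y]_{L_i}$. Let $A\subset D$ be the union of the possible values of $[y]_{L_{i+1}}$, given $\omega_{bk_i}$ and $D$. The second bound for relative entropy gives
\[
 G_i\ge\mathbb E\log\frac{\mu(D)}{\mu(A)},
\]
and the integrand is non-negative. By (c) and \eqref{eqn:doubling}, we have $\cL(A[2^{-\ell}])\le C2^{-\kappa R}2^{-L_i}$.

The radius $r:=\sqrt d\,2^{-L_i}$ lies in $[2^{-\ell},2^{w-\ell}]$, and $A\subset B(y,r)$. So, if $\mu$ is $(\ell,w)$-spread at $y$, then $\mu(A)\le C2^{-\kappa R}\mu(D[3r])$. In other words,
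\[
 \log\frac{\mu(D)}{\mu(A)}\ge\kappa R-C-\log\frac{\mu(D[3r])}{\mu(D)}
\]
on this event. The last logarithm is non-negative, and its expectation is at most $\log\sum_D\mu(D[3r])\le C$. Consequently
\[
 \kappa R\cdot\PP\big(\mu\text{ is $(\ell,w)$-spread at }y\big)\le G_i+C.
\]
Since $w\ge L_1$, every $\ell$ with $w\le\ell<L$ arises from some $i$. Each $i$ accounts for at most $C_1R$ values of $\ell$. Now use \eqref{eqn:telescope}.
\end{proof}

Put $E(a,b):=\HH(\omega_{ab})+F(a,b)$. Both $E$ and $F$ are non-negative and subadditive, and both are at most $C(b-a)$ when $a<b$.

\begin{lem}[Main estimate]\label{lem:mainestimate}
Let $R$ be sufficiently large, let $n$ be a multiple of $R$, and let $Q\ge\psi(n)$ be an integer. If $b=a+n$ and $c=b+Qn\le N$, then
\begin{align*}
 F(a,b)\le{}&\log m_a(n)+C\Big(\sum_{i=0}^{Qn/R-1}F\big(b+iR,b+(i+1)R\big)-F(b,c)\Big)+\frac{CQn}{R}\\
 &+2^{CR}\big(E(a,b)+E(b,c)-E(a,c)+1\big).
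\end{align*}
\end{lem}
\begin{proof}
We apply Proposition~\ref{prop:entropy} with
\[
 U:=\omega_{ab},\quad y:=z_{bc},\quad f_u:=2^{\ell_b-\ell_a}\phi_u,\quad L:=\ell_c-\ell_b,\quad w:=2C_1R+d.
\]
Condition \eqref{eqn:fu} holds with a uniform constant, by Lemma~\ref{lem:distortion}. Here $x=2^{\ell_b-\ell_a}z_{ac}$. So $[x]_L$ is a rescaled copy of $P_{ac}$, and $[x]_0$ is equivalent to $P_{ab}$.

Since $y$ is a function of $\omega_{bc}$, we have $\II(U;y)\le\HH(\omega_{ab})+\HH(\omega_{bc})-\HH(\omega_{ac})$. Together with Lemma~\ref{lem:subadditive}, this gives
\[
 \mathcal I\le E(a,b)+E(b,c)-E(a,c).
\]
The cube $P_{ac}$ contains $\phi_U(y)$, and its diameter is at most $\sqrt d\,2^{-(Q+1)n}\le2^{-n\psi(n)}$. Hence $\HH(U\mid[x]_L,y)\le\log m_a(n)$. It follows that
\begin{align*}
 \HH([x]_L\mid[x]_0,y)&\ge\HH(U\mid y)-\HH(U\mid[x]_L,y)-\HH([x]_0)\\
 &\ge\HH(U)-\mathcal I-\log m_a(n)-\HH(P_{ab})-C\\
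 &\ge F(a,b)-\mathcal I-\log m_a(n)-C.
\end{align*}
Proposition~\ref{prop:entropy} and Lemma~\ref{lem:cost} bound the left-hand side from above. It remains to note that $2^{-w/2}L\le2^{-R}C_1Qn\le CQn/R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:clusters}]
Suppose that there are balanced clusters $\cF\subset I^N$ with $\#\cF\ge2^{\theta N}$ for arbitrarily large $N$. By a diagonal argument, we may pass to a subsequence along which the limits
\[
 f(n):=\lim_{N}\frac1{nN}\sum_{a=0}^{N-n}F(a,a+n),\qquad
 e(n):=\lim_{N}\frac1{nN}\sum_{a=0}^{N-n}E(a,a+n)
\]
exist for every $n\geq1$. The functions $f$ and $e$ take values in $[0,C]$, and the sequences $nf(n)$ and $ne(n)$ are subadditive. In particular,
\begin{equation}\label{eqn:monotone}
 f(n')\le f(n)\quad\text{and}\quad e(n')\le e(n)\qquad\text{whenever $n$ divides $n'$.}
\end{equation}
By (b), the cube $P_{0N}$ takes boundedly many values, so $F(0,N)\ge\theta N-C$. Cut $[0,N]$ into intervals of length $n$ and two shorter ends, in each of the $n$ possible ways. Subadditivity gives $nF(0,N)\le\sum_aF(a,a+n)+Cn^2$. Hence
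\[
 f(n)\ge\theta\qquad\text{for all }n.
\]

Let $R$, $n$ and $Q$ be as in Lemma~\ref{lem:mainestimate}, and put $M:=Q+1$. Average that lemma over $a$, divide by $n$, and let $N\to\infty$. This gives
\[
 \theta\le\frac{\overline m(n)}n+CQ\big(f(R)-f(Qn)\big)+\frac{CQ}R
 +2^{CR}\Big(e(n)+Qe(Qn)-Me(Mn)+\frac1n\Big).
\]
We have $Qf(Qn)\ge Mf(Mn)-f(n)\geq Mf(Mn)-f(R)$ and $e(Qn)\le e(n)$. Thus
\begin{equation}\label{eqn:averaged}
 \theta\le\frac{\overline m(n)}n+CM\big(f(R)-f(Mn)\big)+\frac{CM}R
 +2^{CR}\Big(M\big(e(n)-e(Mn)\big)+\frac1n\Big).
\end{equation}

Now let $j$ be large, and suppose that $\psi(T_{j+3})\le j^2$. Put $R:=T_j$ and $h:=2^{R^2}$. Let $M$ be the least power of two with $M\ge\psi(T_{j+3})+1$, so that
\[
 2\le M\le4\psi(T_{j+3})\le4j^2\le R.
\]
By \eqref{eqn:monotone}, the numbers $e(RM^i)$ do not increase with $i$. So there is $i$ with $h\le i<2h$ for which $n:=RM^i$ satisfies
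\[
 e(n)-e(Mn)\le C/h.
\]
Moreover,
\[
 Mn\le R^{2h+1}\le2^{2^{2^R}}=T_{j+3}.
\]
Hence $M-1\ge\psi(n)$, and \eqref{eqn:averaged} applies. Its first, third and fourth terms tend to zero as $j\to\infty$. Since $Mn$ is a power of two, it divides $T_{j+3}$, and so $f(Mn)\ge f(T_{j+3})$. We conclude that
\[
 \frac1{\psi(T_{j+3})}\le\frac C\theta\big(f(T_j)-f(T_{j+3})\big).
\]
If instead $\psi(T_{j+3})>j^2$, then the left-hand side is less than $j^{-2}$. The sequence $f(T_j)$ is bounded and non-increasing, so $\sum_j1/\psi(T_j)$ converges. This contradicts \eqref{eqn:divergence}.
\end{proof}

\section{Approximation by subfamilies}\label{sec:approximation}

Any large family of overlapping pieces contains a large balanced cluster, once we group the levels of the system. The passage to balanced subsystems plays a similar role in \cite[Section~5]{RU}.

For an integer $R_0\geq1$, let $\Phi_{R_0}$ be the system whose $k$-th level consists of the maps $\phi_u$ with $u\in I^{(k-1)R_0+1,kR_0}$. If $\Phi$ is regular or thin, then so is $\Phi_{R_0}$. If $\Phi$ is $\psi$-separated, then $\Phi_{R_0}$ is $\psi'$-separated for $\psi'(n):=R_0\psi(R_0n)$, since its function $\overline m$ is at most $R_0\overline m(R_0n)$. Finally, $\psi'$ inherits \eqref{eqn:divergence}, because $R_0T_j\le T_{j+1}$ for large $j$.

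\begin{proof}[Proof of Theorem~\ref{thm:overlaps}]
Put $\alpha:=0$ if $\Phi$ is thin, and $\alpha:=\max(0,B^*(\Phi)-1)$ otherwise. Suppose that, for some $\eps\in(0,1)$ and arbitrarily small $r$, a ball of radius $r$ meets $X_\omega$ for at least $r^{-\alpha-\eps}$ words $\omega\in\cW(r)$. These words have size comparable to $r$ and length comparable to $\log(1/r)$.

Let $R_0$ be large, with $\eta^{R_0}\le1/2$. In this proof, constants called $C$ do not depend on $R_0$. Delete fewer than $R_0$ symbols from the end of each word, so that its length becomes a multiple of $R_0$, and keep only the most frequent length $NR_0$. As $r\to0$, at least $r^{-\alpha-\eps+o(1)}$ distinct words remain. We regard them as words of length $N\le C\log(1/r)/R_0$ in the system $\Phi_{R_0}$.

For each such word, the sequence $\ell_k=\lfloor\log(1/r_{\omega_{0k}})\rfloor$ has increments between $1$ and $CR_0$. Keep only the words with the most frequent sequence. This reduces their number by a factor of at most $(CR_0)^N$. The resulting family satisfies (a) and (b) of Definition~\ref{defn:cluster}, and $2^{\ell_N}\le C/r$. If $\Phi$ is thin, then (c) holds too, by \eqref{eqn:doubling} and because $Y\subset J_v$.

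If $\Phi$ is not thin, we reduce the family once more. Put $s:=B^*(\Phi)+\eps/8$, $\sigma:=1-\eps/8$ and $W_k:=\ell_k-\ell_{k-1}$. Each symbol occurring in position $k$ has size at least $2^{-W_k-1}$. Since $\sup_{t,n}Z_{t,n}(s)<\infty$, there are at most $C2^{sW_k}$ such symbols. Divide them into at most $C2^{(\alpha+\eps/4)W_k}$ classes, each with at most $2^{\sigma W_k}$ elements. Keep only the words with the most frequent sequence of classes. This costs a factor of at most $C^N2^{(\alpha+\eps/4)\ell_N}$. Now the set $Y$ in (c) is covered by $2^{\sigma(\ell_{k'}-\ell_k)}$ sets of diameter $C2^{-(\ell_{k'}-\ell_b)}$. So (c) holds with $\kappa=1-\sigma$.

Choose $R_0$ so large that the factors $(CR_0)^N$ and $C^N$ together are at most $r^{-\eps/4}$. In both cases we have found, for arbitrarily small $r$, a balanced cluster for $\Phi_{R_0}$ with at least $r^{-\eps/4}$ elements. Its constants do not depend on $r$, and its length $N$ is comparable to $\log(1/r)$. This contradicts Proposition~\ref{prop:clusters}.
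\end{proof}

We keep the notation $\alpha$, so that $\cN(r)\le r^{-\alpha-o(1)}$.

\begin{proof}[Proof of the first half of Theorem~\ref{thm:main} and of Corollary~\ref{cor:autonomous}]
If $s>B(\Phi)$, then $\liminf_nZ_{0,n}(s)=0$. Covering $J(\Phi)$ by the pieces of level $n$ gives $\HD(J(\Phi))\le B(\Phi)$, as in \cite[Section~2]{RU}.

Now let $0<s<B(\Phi)$, so that $\inf_nZ_{0,n}(s)>0$. We use the measure from the proof of \cite[Theorem~3.2]{RU}, but on the symbolic space. Let $\nu_N$ be a probability measure on $I^\infty$ that gives the cylinder of each $\omega\in I^N$ mass $r_\omega^s/Z_{0,N}(s)$. By Lemma~\ref{lem:distortion}, the cylinder of a word $\omega\in I^n$ with $n\le N$ has mass at most $K^sr_\omega^s/Z_{0,n}(s)\le Cr_\omega^s$. A weak limit point $\nu$ of the $\nu_N$ satisfies the same bound. Hence
\[
 \nu\big(\pi^{-1}(B(x,r))\big)\le C\,\cN(r)\,r^s\le r^{s-\alpha-o(1)},
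\]
uniformly in $x$. By the mass distribution principle,
\[
 B(\Phi)-\alpha\le\HD(J(\Phi))\le B(\Phi).
\]
In Theorem~\ref{thm:main} we have $\alpha=0$. In Corollary~\ref{cor:autonomous} we have $B^*(\Phi)=B(\Phi)$, so the left-hand side is at least $\min(1,B(\Phi))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:coding}]
The map $\pi$ is Lipschitz, so it increases none of the four dimensions. Conversely, the preimage of a ball of radius $r$ is covered by $\cN(r)=r^{-o(1)}$ cylinders of diameter at most $r$. Pulling back covers of $\pi(E)$ gives the reverse inequalities for the Hausdorff and box dimensions. For packing dimension, use its description by countable decompositions and upper box dimension.
\end{proof}

\section{Counterexamples to Bowen's Formula}\label{sec:counterexamples}

We now show that \eqref{eqn:divergence} is necessary, which completes the proof of Theorem~\ref{thm:main}.

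\begin{thm}[Counterexamples for convergent series]\label{thm:counterexample}
Suppose that $\sum_j1/\psi(T_j)<\infty$, and let $\eps>0$. There are numbers $c_k\in(0,2^{-k}]$ such that the system
\[
 \Phi^{(k)}:=\{x\mapsto x/2,\ x\mapsto x/2+2^{k-1}c_k\}
\]
on $[0,1]$ is uniformly $\psi$-separated, has no exact overlaps, and has a limit set of upper box dimension less than $\eps$.
\end{thm}

For any such system $Z_{t,n}(1)=1$, so $B(\Phi)=B^*(\Phi)=1$. Labelling the two maps by $0$ and $1$, we have
\begin{equation}\label{eqn:explicit}
 \phi_u(y)=2^{-n}y+2^t\sum_{k=t+1}^{t+n}u_kc_k,\qquad\pi(\omega)=\sum_{k\ge1}\omega_kc_k .
\end{equation}

\begin{proof}
For each $i$, the $k$-th symbol will be recorded in one binary position $p_i(k)$. These records distinguish words of length up to about $8^i$. They are confined to a sparse set of windows, and many values of $i$ share the same windows. The resulting carries are harmless as long as the windows are long enough, and this is why one set of windows can serve a whole step of the tower.

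Put $q_j:=\lfloor\min(j^2,\psi(T_{j-1})/320)\rfloor$. This sequence is non-decreasing. Choose $j_0\geq5$ such that $q_{j_0}\ge1$ and $2\sum_{j\ge j_0}1/q_j<\eps$. For $j\ge j_0$, let
\[
 G_j:=\{i\in\N:T_j\le8^i<T_{j+1}\},\qquad W_j:=\min_{i\in G_j}8^i .
\]
Then $\#G_j\le T_j\le W_j$. Let $S_j$ be the union of the \emph{windows}
\[
 \Z\cap[hq_jW_j,\ hq_jW_j+W_j),\qquad h\ge1.
\]
Only indices $i$ in one of the sets $G_j$, $j\geq j_0$, are used below. For $i\in G_j$, put $M_i:=8^iq_j$. Note that $M_{i+1}\ge8M_i$.

Each interval $[hM_i,(h+1)M_i)$ with $h\geq1$ contains exactly $8^i$ elements of $S_j$; number them from $0$ to $8^i-1$. For $k\in[hM_i,(h+1)M_i)$ with $h\geq0$, let $p_i(k)$ be the element of $S_j$ in $[(h+2)M_i,(h+3)M_i)$ whose number is congruent to $k$ modulo $8^i$. Then
\begin{equation}\label{eqn:positions}
 k+M_i<p_i(k)<k+3M_i .
\end{equation}
The map $p_i$ is injective on any $8^i$ consecutive integers, and it takes each value at most $q_j$ times. By \eqref{eqn:positions}, $p_i(k)$ increases strictly with $i$. Hence
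\[
 c_k:=\sum_i2^{-p_i(k)}\in(0,2^{-k}].
\]

\emph{Separation.} Let $u\ne v$ belong to $I^{t+1,t+n}$, and let $i$ be the least index in use with $8^i\ge8n$. Put
\[
 \Sigma_{i'}:=\sum_{k=t+1}^{t+n}(u_k-v_k)2^{-p_{i'}(k)} .
\]
For $i'\ge i$, the exponents in this sum are distinct. So $0<|\Sigma_{i'}|\le2^{-t-M_{i'}}$. For $i'<i$, the number $\Sigma_{i'}$ is an integer multiple of $2^{-t-M_i/2}$, because $n+3M_{i'}\le M_i/2$. It follows that $\sum_{i'\le i}\Sigma_{i'}$ is not zero. This sum is an integer multiple of $2^{-t-4M_i}$, while $\sum_{i'>i}|\Sigma_{i'}|\le2^{1-t-8M_i}$. By \eqref{eqn:explicit},
\[
 |\phi_u(y)-\phi_v(y)|\ge2^{-5M_i}.
\]
In particular, there are no exact overlaps. If $n$ is large and $i\in G_j$, then $T_j\le8^i<64n$, and so $T_{j-1}\le n$. Thus $5M_i\le320nq_j\le n\psi(n)$, which is \eqref{eqn:uniformsep}.

\emph{Dimension.} Fix a large integer $P$. In the expansion
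\[
 \pi(\omega)=\sum_{k,i}\omega_k2^{-p_i(k)},
\]
discard all terms with $p_i(k)>P$. For each $k$, the discarded terms total at most $2^{-\max(P,k)}$. So the error is at most $(P+1)2^{-P}$.

The remaining terms with $i\in G_j$ lie in at most $P/(q_jW_j)$ windows of $S_j$. Each position in a window receives at most $q_j\#G_j\le j^2W_j\le2^{W_j}$ of these terms. Their total in one window is therefore a fixed power of two times a non-negative integer less than $2^{2W_j}$. Hence the truncated sum takes at most
\[
 \prod_{j\ge j_0}2^{2P/q_j}
\]
values. The upper box dimension of $J(\Phi)$ is thus at most $2\sum_{j\ge j_0}1/q_j<\eps$.
\end{proof}

\begin{remark}
The function $k\mapsto p_i(k)-k$ has period $M_i$. So the translations $2^{k-1}c_k$ form a uniform limit of periodic sequences, and the counterexample is almost periodic in time.
\end{remark}

For $d\ge2$, some hypothesis on room is plainly needed, as one sees by placing a system with $B(\Phi)>1$ on a line. On the line itself, it might seem enough to assume that $B(\Phi)<1$. This is not so.

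\begin{prop}[Failure for lack of room]\label{prop:room}
There is a regular system of similarities on $[0,2]$, uniformly $\psi$-separated for a constant $\psi$, with $B(\Phi)=1/2$ and $\HD(J(\Phi))\le3/8$.
\end{prop}
\begin{proof}
Let $\tau:=\sum_{k\ge1}2^{-8^k}$. For $h=8^k$, there is an odd integer $p$ with $|\tau-p2^{-h}|\le2^{1-8h}$. Consider the four maps
\[
 x\mapsto(x+a+b\tau)/2,\qquad a,b\in\{0,1\}.
\]
Two different compositions of length $n$ differ by the constant $2^{-n}(a'+b'\tau)$, where $a',b'$ are integers, not both zero, and $|b'|<2^n$. Take $h=8^k$ with $n<h\le8n$. Then $a'+b'p2^{-h}$ is a non-zero multiple of $2^{-h}$, so $|a'+b'\tau|\ge2^{-h-1}$. Thus any system built from these maps is uniformly $\psi$-separated for a constant $\psi$.

Let $n_i:=2h_i$, where $h_i:=8^{2^i}$. At the times in the intervals $(n_i,4n_i]$, use only $x\mapsto x/2$. At all other times, use all four maps. The times of the second kind have lower density $1/4$, so $B(\Phi)=1/2$.

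On the other hand, every point of $J(\Phi)$ is within $C2^{-4n_i}$ of a number $2^{-n_i}(a'+b'\tau)$ with integers $0\le a',b'<2^{n_i}$. This number is within $2^{1-8h_i}=2^{1-4n_i}$ of $2^{-3n_i/2}\Z$. So $J(\Phi)$ is covered by $C2^{3n_i/2}$ intervals of length $2^{-4n_i}$.
\end{proof}

\section{Examples of Separated Systems}\label{sec:examples}

We briefly verify Definition~\ref{defn:separated} in some natural cases. In parts (b) and (c), the subsets $\Phi^{(n)}$ may be chosen in any way.

\begin{prop}[Sufficient conditions for separation]\label{prop:examples}
A regular system $\Phi$ is $\psi$-separated for a constant $\psi$ in each of the following cases.
\begin{enumerate}
\item[(a)] $\Phi$ satisfies the open set condition.
\item[(b)] Each $\Phi^{(n)}$ is a subset of a fixed finite set of similarities of $\R$. For some $c>0$ and all $n$, any two different words of length $n$ in this set that have the same linear part differ by a translation of size at least $c^n$.
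\item[(c)] Each $\Phi^{(n)}$ is a subset of a fixed finite set of M\"obius maps of the line, which have rational coefficients and freely generate a free group.
\item[(d)] $\Phi$ arises from a given system by translating each map by an independent random vector, uniformly distributed in a fixed small ball. Here we assume that all these perturbations are regular with the same constants, and the conclusion holds almost surely.
\end{enumerate}
\end{prop}

The condition in (b) holds whenever the similarities have algebraic coefficients and generate a free semigroup; see \cite{hochman}.

\begin{proof}
Put $\Delta:=2^{-n\psi}$, where $\psi$ is a sufficiently large constant.

(a) The words of length $n$ fall into $O(n)$ classes of comparable size, and all these sizes exceed $\Delta$. By comparing volumes, only boundedly many pieces from each class can meet a ball of radius $\Delta$. So $m_t(n)=O(n)$.

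(b) Words of length $n$ have only polynomially many linear parts, and $m_t(n)$ is at most their number.

(c) Represent the maps by integer matrices $g_u$ with entries at most $C^n$. The condition $|\phi_u(y)-x|\le\Delta$ implies $|\langle g_u,\xi\rangle|\le C^n\Delta$, where $\xi$ is the singular matrix with rows $(y,1)$ and $(-xy,-x)$. Consider the linear span of the matrices $g_u$ that satisfy the condition. By Cramer's rule, its dimension is at most three.

If the dimension is three, then the span has an integer normal vector $\xi'$ of size at most $C^n$, and $\xi$ is within $C^n\Delta$ of $\R\xi'$. So $|\det\xi'|\le C^n\Delta<1$, and $\xi'$ has rank one. This means that the maps $\phi_u$ all agree at some point of the projective line. If the dimension is at most two, then for fixed $v$ the matrices $g_v^{-1}g_u$ commute.

In both cases, the maps $\phi_v^{-1}\phi_u$ lie in a solvable subgroup of a free group, and hence in a cyclic subgroup. Such a subgroup has at most $4n+1$ elements of length at most $2n$. So $m_t(n)\le4n+1$.

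(d) Suppose that $m_t(n)>q$. Then among the words counted there are $u,v,v'$ such that $v$ and $v'$ first differ from $u$ at times $k<k'$, respectively. Cancel the common prefixes, and replace $y$ by a point of a fixed $\Delta$-net of $X$. At this point, the tails of $u$ and $v$ from time $k$ agree up to $C\rho^{-n}\Delta$. So do the tails of $u$ and $v'$ from time $k'$.

Each of these two events has probability at most $(C\rho^{-n}\Delta)^d$, conditionally on the perturbations at times later than $k$ or $k'$, respectively. Hence
\[
 \PP(m_t(n)>q)\le C\Delta^{-d}q^{3n}(\rho^{-n}\Delta)^{2d},
\]
which tends to zero as $n\to\infty$. For $t$ in a fixed residue class modulo $n$, these events are independent. Since $m_t(n)\le q^n$, the strong law of large numbers gives $\overline m(n)=o(n)$ almost surely.
\end{proof}

\section{Appendix: Intersections of Moran sets}

We prove Theorem~\ref{thm:intersections} by regarding $A-\tau A'$ as the limit set of a non-autonomous system. This system need not be uniformly separated, but it is separated on average.

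\begin{proof}[Proof of Theorem~\ref{thm:intersections}]
Choose an integer $G$ at least as large as all $b_n$ and $b'_n$. Let $P_t$ be the largest of the products $b_1\cdots b_n$, $n\geq0$, that does not exceed $G^t$. Then $P_0=1$ and $G^{t-1}<P_t\le G^t$. By grouping digits, we can write
\[
 A=\Big\{\sum_{t\ge1}\frac{a_t}{P_t}:a_t\in E_t\Big\},\qquad E_t\subset\Z\cap[0,P_t/P_{t-1}).
\]
Define $P'_t$ and $E'_t$ in the same way for $A'$. On a sufficiently large interval, the maps
\[
 \phi^{(t)}_{(a,a')}(x):=\frac xG+G^{t-1}\Big(\frac a{P_t}-\frac{\tau a'}{P'_t}\Big),\qquad(a,a')\in E_t\times E'_t,
\]
form a regular system $\Phi$. Its coding map sends a pair of expansions, of points $x\in A$ and $x'\in A'$, to $x-\tau x'$. Counting words shows that $B^*(\Phi)\le B^*(A)+B^*(A')$.

If $x\in A\cap(\tau A'+z)$, then the corresponding piece of level $t$ contains $z$, and its word determines $x$ up to $1/P_t$. So the intersection is covered by $\cN(G^{-t})$ intervals of length $G^{1-t}$. By Theorem~\ref{thm:overlaps}, it suffices to show that $\Phi$ is $\psi$-separated for $\psi=\log^*$.

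Fix a large $n$, and put $\Delta:=2^{-n\log^*n}$. For $u\in I^{t+1,t+n}$ we have
\[
 \phi_u(y)=G^{-n}y+G^t\Big(\frac{a}{P_{t+n}}-\frac{\tau a'}{P'_{t+n}}\Big),
\]
where the integers $0\le a,a'<G^{n+1}$ determine $u$. Call $t$ \emph{bad} if $m_t(n)>1$, and put $\tau_t:=\tau P_{t+n}/P'_{t+n}$. The numbers $|\tau_t|$ are bounded above and away from zero.

If $t$ is bad, then $|k-\tau_tk'|\le2G^n\Delta$ for some integers $k,k'$, not both zero, with $|k|,|k'|<G^{n+1}$. As $n$ is large, neither of them is zero. So $|\tau_t|$ is within $2G^n\Delta$ of a rational number of height less than $G^{n+1}$.

Suppose that $t<t'$ are both bad. Then the rational number $\lambda:=\tau_{t'}/\tau_t$ is within $CG^n\Delta$ of a rational number $\lambda'$ of height at most $G^{2n+2}$. The height of $\lambda$ is at most $G^{t'-t+1}$, and by independence it is at least $2^{c(t'-t)}$. If $\lambda=\lambda'$, it follows that $t'-t\le Cn$. If $\lambda\ne\lambda'$, then
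\[
 G^{-(t'-t+1)}G^{-(2n+2)}\le|\lambda-\lambda'|\le CG^n\Delta,
\]
and hence $t'-t\ge(n\log^*n)/C$.

Consequently, an interval of length less than $(n\log^*n)/C$ contains at most $Cn+1$ bad times. The bad times thus have upper density at most $C/\log^*n$. Since $\log m_t(n)\le Cn$ for all $t$, we obtain $\overline m(n)/n\le C/\log^*n\to0$.
\end{proof}

\end{document}
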